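\documentclass[10pt]{article}
\usepackage[a4paper, total={6.5in, 8.8in}]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumerate,cite,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\renewcommand{\d}{\mathrm{d}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\renewcommand{\epsilon}{\varepsilon}
\newcommand{\D}{\mathrm{D}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\la}{\lesssim}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cG}{\mathcal{G}}
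\newcommand{\cU}{\mathcal{U}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\ba}{\mathbf{a}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

\title{Finite energy Yang--Mills--Higgs fields \\ on globally hyperbolic spacetimes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the Yang--Mills--Higgs equations in temporal gauge are globally well-posed for large $H^1_{\mathrm{loc}}\times L^2_{\mathrm{loc}}$ data on every smooth globally hyperbolic four dimensional spacetime, for any compact gauge group and any bundle. The solution loses no regularity, is a locally Lipschitz function of the data, and is unique among all weak solutions which are locally bounded in the energy space. This extends Taujanskas's $H^2\times H^1$ theorem on the Einstein cylinder by one derivative and to arbitrary backgrounds. As applications we obtain an invertible finite energy scattering operator on asymptotically de Sitter spacetimes, and pointwise decay rates on de Sitter and Minkowski space for $H^s\times H^{s-1}$ data with $s>3/2$.
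\end{abstract}

\section{Introduction}

On Minkowski space the large data Cauchy problem for Yang--Mills fields is well understood. Eardley and Moncrief \cite{EM} proved global existence for the Yang--Mills--Higgs equations with $H^2\times H^1$ data. Klainerman and Machedon \cite{KM95} reached the energy space $H^1\times L^2$ for the Yang--Mills equations by means of their null form estimates \cite{KM93}. Other proofs of their theorem were given by Oh \cite{Oh} and by Oh and Tataru \cite{OT}, and Keel \cite{Keel} treated Higgs potentials of critical growth. Below the energy norm there are the local theory of Tao \cite{Tao} and the global theory of Gavrus \cite{Gavrus}. For the abelian system, uniqueness in the energy space without auxiliary spacetime norms is proved in \cite{MN,ST,Pecher}.

Less is known on curved spacetimes. Chru\'sciel and Shatah \cite{CS} proved global existence for pure Yang--Mills fields on globally hyperbolic spacetimes, for data which are in effect $H^3\times H^2$; see also Ghanem \cite{Ghanem}. Taujanskas \cite{Tau} proved global existence for the conformally invariant Yang--Mills--Higgs equations with large $H^2\times H^1$ data on the Einstein cylinder $\R\times\mathbb S^3$. This removed the smallness assumption of Choquet-Bruhat and Christodoulou \cite{CBC}, and gave decay rates on de Sitter and Minkowski space. At the energy level the closest result we know is that of Nicolas and Taujanskas \cite{NT}, who construct global finite energy solutions of the abelian system on the Einstein cylinder. They work in Lorenz gauge, and lose an arbitrarily small amount of regularity in the scalar field and a little over half a derivative in the potential. Both \cite{Tau} and \cite{NT} transplant Minkowskian estimates by conformal maps, and so rely on conformal flatness.

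Our main result, Theorem \ref{thm:main}, is global well-posedness of the Yang--Mills--Higgs equations in temporal gauge in $H^s_{\mathrm{loc}}\times H^{s-1}_{\mathrm{loc}}$, for every $s\geq1$, on an arbitrary smooth globally hyperbolic four dimensional spacetime. There is no restriction on the size of the data, on their behaviour at spatial infinity, or on the topology of the bundle. The Higgs field may have a variable mass term of either sign. Uniqueness holds among all distributional solutions which are locally bounded in $H^1\times L^2$. The existence theorem of \cite{Tau} is the case $s=2$ on $\R\times\mathbb S^3$ with conformal coupling. To our knowledge the case $s=1$ is new on general backgrounds even for pure Yang--Mills fields and for abelian groups, and new on the Einstein cylinder for non-abelian groups.

The proof has three parts. The first is a small data theory for a nearly flat, time-dependent metric on a torus. Following Tao \cite{Tao}, we split the potential into a divergence-free part, which solves a wave equation, and a curl-free part, which is gauged away initially and then recovered from the Gauss constraint. In place of his Fourier restriction norms we use local energy decay, and put the curl-free part in a Besov--Morrey space. The only null form estimate needed is the basic one, due to Sogge \cite{Sogge} for variable coefficients. We include a proof for time-dependent metrics, by the method of Klainerman and Rodnianski \cite{KR}.

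The second part is uniqueness. Since the flow is symplectic, its Lipschitz bound in $H^1\times L^2$ yields by duality a bound in terms of the $L^2\times H^{-1}$ distance between data. In this weaker norm any weak solution is tangent to the flow at almost every time, which forces it to be a flow line. The tangency argument is familiar from Bressan's work on conservation laws \cite{Bressan}, and symplectic duality has recently been used by Luo and Zheng \cite{LZ} to prove unconditional uniqueness for the cubic Schr\"odinger equation. Here both must be reconciled with the constraint and with causality. We do this by allowing data which violate the constraint by a sufficiently regular error. The third part is the passage to large data by scaling, Uhlenbeck's lemma and finite speed of propagation, in the spirit of \cite{KM95,OT}.

Sections \ref{sec:YMH} and \ref{sec:notation} fix the equations and the notation. Section \ref{sec:torus} contains the bilinear estimates and Section \ref{sec:local} the local theory. The main theorem is proved in Section \ref{sec:global} and applied to scattering and decay in Section \ref{sec:asymptotics}. Two linear estimates are proved in the appendix.

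\section{The Yang--Mills--Higgs Equations}\label{sec:YMH}

Let $\mathrm G$ be a compact matrix group. We equip its Lie algebra $\mathfrak g$ with an invariant scalar product $\langle\cdot,\cdot\rangle$ and an orthonormal basis $\{\theta_\alpha\}$. Let $W$ be a finite dimensional orthogonal representation of $\mathrm G$, and for $\phi,\phi'\in W$ put $\cJ(\phi,\phi')=(\theta_\alpha\phi\cdot\phi')\theta_\alpha$. Let $V\geq0$ be a $\mathrm G$-invariant homogeneous quartic polynomial on $W$, possibly zero, with gradient $V'$.

Let $(M,g)$ be a smooth globally hyperbolic spacetime of signature $(+,-,-,-)$, let $P\to M$ be a principal $\mathrm G$-bundle, and let $m\in C^\infty(M)$. The unknowns are a connection $A$ on $P$, with curvature $F$ and covariant derivative $\D$, and a section $\phi$ of $P\times_{\mathrm G}W$. The Lagrangian
\[ \mathcal L=-\tfrac14\langle F_{ab},F^{ab}\rangle+\tfrac12\D_a\phi\cdot\D^a\phi-\tfrac12m|\phi|^2-V(\phi) \]
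gives the field equations
\begin{equation}\label{YMH}
\D^bF_{ab}=\cJ(\phi,\D_a\phi),\qquad \D^a\D_a\phi+m\phi+V'(\phi)=0 .
\end{equation}
The Lagrangian of \cite{Tau} has $V$ a multiple of $|\phi|^4$ and $m=R/6$, where $R$ is the scalar curvature.\footnote{The current in \eqref{YMH} has the sign dictated by the Lagrangian and by $\D=\nabla+A$. It is printed with the opposite sign in the preprint of \cite{Tau}.} The equations keep their form under
\begin{equation}\label{conformal}
\hat g=\omega^2g,\qquad \hat A=A,\qquad\hat\phi=\omega^{-1}\phi,\qquad \hat m-\tfrac16\hat R=\omega^{-2}\big(m-\tfrac16R\big).
\end{equation}

Let $\Sigma$ be a smooth spacelike Cauchy surface. By \cite{BS} we may write $M=\R\times\Sigma$ and $g=N^2(\d t^2-h_t)$, where each $\Sigma_t=\{t\}\times\Sigma$ is a Cauchy surface and $\Sigma_0=\Sigma$. The transformation \eqref{conformal} with $\omega=N^{-1}$ preserves local Sobolev regularity, so from now on
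\[ g=\d t^2-h_t. \]
We identify $P$ with $\R\times P|_\Sigma$ and impose the temporal gauge $A_0=0$. Spatial indices are raised with $h$, and a dot denotes $\partial_t$. In local coordinates put
\[ \sqrt h=(\det h_{ij})^{1/2},\qquad\gamma^{ij}=\sqrt h\,h^{ij},\qquad \bu=(A,\phi,E,\pi). \]
Then \eqref{YMH} is equivalent to the evolution equations
\begin{equation}\label{evol}
\begin{aligned}
\gamma^{ij}\dot A_j&=E^i, &\qquad \dot E^i&=\D_j(\sqrt h\,F^{ji})-\gamma^{ij}\cJ(\phi,\D_j\phi),\\
\sqrt h\,\dot\phi&=\pi, & \dot\pi&=\D_i(\gamma^{ij}\D_j\phi)-\sqrt h\,\big(m\phi+V'(\phi)\big),
\end{aligned}
\end{equation}
where now $\D_i=\partial_i+A_i$, together with the constraint
\begin{equation}\label{gauss}
\rho(\bu):=\partial_iE^i+[A_i,E^i]+\cJ(\phi,\pi)=0 .
\end{equation}
We abbreviate \eqref{evol} to $\dot\bu=\Xi(t,\bu)$.

We shall use four standard facts about smooth solutions of \eqref{evol}. None of them requires \eqref{gauss}.
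\begin{enumerate}[(F1)]
\item If $F_{ij}$ and $\D_i\phi$ are added as unknowns, \eqref{evol} becomes a semilinear symmetric hyperbolic system, and the relations defining the new unknowns propagate. Hence smooth data on a closed manifold have unique smooth local solutions. These depend smoothly on parameters, propagate causally, and continue as long as their $H^3\times H^2$ norm is bounded.
\item The system is Hamiltonian, with a time-dependent Hamiltonian. Hence on a closed manifold the form
\[ \Omega(\bu,\bu')=\int\big(\langle A_i,E'^i\rangle+\phi\cdot\pi'-\langle A'_i,E^i\rangle-\phi'\cdot\pi\big)\,\d x \]
is constant in time on any pair of solutions of the linearized equations.
\item The system is invariant under time-independent gauge transformations
\[ U\cdot\bu=(UAU^{-1}-\d U\,U^{-1},\,U\phi,\,UEU^{-1},\,U\pi), \]
and $\rho(U\cdot\bu)=U\rho(\bu)U^{-1}$. The corresponding conservation law is $\partial_t\rho(\bu)=0$.
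\item The densities
\begin{gather*}
\mathfrak e=\tfrac12\sqrt h\,\big(|\dot A|_h^2+\tfrac12\langle F_{ij},F^{ij}\rangle+|\dot\phi|^2+h^{ij}\D_i\phi\cdot\D_j\phi+|\phi|^2+2V(\phi)\big),\\
\mathfrak p^j=\sqrt h\,\langle F^{ji},\dot A_i\rangle+\gamma^{ij}\D_i\phi\cdot\dot\phi
\end{gather*}
satisfy $|\mathfrak p|_h\leq\mathfrak e$ and $\partial_t\mathfrak e-\partial_j\mathfrak p^j\leq C\mathfrak e$, where $C$ depends only on local bounds for $h$ and $m$.
\end{enumerate}

\section{Conventions and Notation}\label{sec:notation}

We write $\bu\in\cH^s$ if $(A,\phi)\in H^s$ and $(E,\pi)\in H^{s-1}$. On $\Sigma$ these spaces are defined through smooth local trivializations. Applied to fields, $\d$ is the spatial exterior derivative. The ball $\{|x|<r\}$ is denoted by $B_r$, and $\T^3=(\R/6\mathbb Z)^3$. In the norm $L^pL^q$ time is the outer variable, while $L^q_xL^p_t$ denotes the other order. By Sobolev embedding, $\Xi$ is continuous from $\R\times\cH^1_{\mathrm{loc}}$ to $\cH^0_{\mathrm{loc}}$ and bounded on bounded sets.

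\begin{definition}\label{def:weak}
Let $\cU$ be open in $M$, or relatively open in $M^+=\{t\geq0\}$. A \emph{box} is a product $I\times B$ of a compact interval and a coordinate ball, with compact closure in $\cU$. A \emph{weak solution} on $\cU$ is a distributional solution of \eqref{evol} and \eqref{gauss} which lies in $L^\infty(I;\cH^1(B))$ for every box. It is an \emph{$\cH^s$ solution} if it lies in $C(I;\cH^s(B))$ for every box.
\end{definition}

A weak solution is locally Lipschitz in time with values in $\cH^0_{\mathrm{loc}}$. It therefore has a representative which is weakly continuous in $\cH^1_{\mathrm{loc}}$, and we always use this one. In particular its data are defined at every time. By Rellich's theorem they satisfy \eqref{gauss} at every time.

On $\T^3$ we have the product rule $H^a\cdot H^b\subset H^c$ when $a+b>0$, $c\leq\min(a,b)$ and $c\leq a+b-\frac32$, provided the last two inequalities are not both equalities. Also $H^1\cdot H^{-1}\subset H^{-2}$ and $L^1\subset H^{-2}$. For $s\geq1$ the usual paraproduct decomposition gives
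\begin{align}
\|ff'\|_{H^s}&\la\|f\|_{H^2}\|f'\|_{H^s}+\|f\|_{H^{s+1}}\|f'\|_{H^1},\label{prod1}\\
\|ff'\|_{H^{s-3/2}}&\la\|f\|_{H^1}\|f'\|_{H^{s-1}}+\|f\|_{H^s}\|f'\|_{L^2},\label{prod2}\\
\|f_1f_2f_3\|_{H^{s-1}}&\la\sum_i\|f_i\|_{H^s}\prod_{j\neq i}\|f_j\|_{H^1}.\label{prod3}
\end{align}
The letters $\lambda,\mu,\nu$ range over $1,2,4,\dots$, and $w_\lambda=P_\lambda w$ are the inhomogeneous Littlewood--Paley pieces of $w$ in $x$. We write $\mu\ll\lambda$ for $\mu\leq\lambda/16$, and $w_{\ll\lambda}=\sum_{\mu\ll\lambda}w_\mu$. An \emph{operator of order $n$} is a family $S(t)$ of pseudodifferential operators on $\T^3$ whose symbols, with two time derivatives, are bounded in $S^n_{1,0}$. Only finitely many symbol seminorms enter any of our estimates.

\section{Bilinear Estimates on the Torus}\label{sec:torus}

Fix $s_0\geq1$ and $0<\eta<\frac1{10}$, and let $J=[0,1]$. In this section and the next, $s$ denotes any of the numbers $1$, $3$, $s_0$. We work on $J\times\T^3$ with the trivial bundle, and assume that $h$ and $m$ are smooth and
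\begin{equation}\label{flat}
\|h_{ij}-\delta_{ij}\|_{C^k(J\times\T^3)}+\|m\|_{C^k(J\times\T^3)}\leq\epsilon_0 .
\end{equation}
Here $k$ is large and $\epsilon_0$ is small. In particular, causal curves satisfy $|\d x/\d t|\leq1+\eta$. The numbers $k$, $\epsilon_0$ and all implicit constants depend only on $s_0$, $\eta$, $\mathrm G$, $W$ and $V$. Spacetime norms are taken over $I\times\T^3$, where $I\subset J$ is any closed interval containing a given time $t_0$. All functions in this section are smooth. Put
\[ \Box=\partial_t^2-h^{ij}\partial_i\partial_j,\qquad \dv A=\partial_i(\gamma^{ij}A_j),\qquad L=\dv\d,\qquad \Pi=1-\d L^{-1}\dv,\qquad \cI w=\int_{t_0}^tw\,\d t'. \]
Here $L^{-1}$ inverts $L$ on functions of mean zero and annihilates constants. It is an operator of order $-2$, so $\Pi$ has order $0$. We have $\Pi\d=0$ and $\dv\Pi=0$. Since $\partial_tL^{-1}=-L^{-1}\dot LL^{-1}$, the operators $\dot\Pi$ and $\ddot\Pi$ have norm $O(\epsilon_0)$ on $H^{s-1}$.

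\subsection{Function Spaces}

Define the Morrey norms
\[ \|f\|_{\cM}=\sup_{x_0,\,r>0}r^{-1/2}\|f\|_{L^2(x_0+B_r)},\qquad \|w\|_{\cM_q}=\big\|\,\|w\|_{L^q_t}\big\|_{\cM}. \]
Then $\|f\|_{L^2}\la\|f\|_{\cM}\la\|f\|_{L^3}$ and $\|w\|_{\cM_2}\la\|w\|_{L^2L^3}$. The kernel of $P_\nu$ is bounded by a multiple of $k_\nu(x)=\nu^3(1+\nu|x|)^{-4}$, and
\begin{equation}\label{morrey}
\|k_\nu*f\|_{\cM}\la\|f\|_{\cM},\qquad\|k_\nu*f\|_{L^\infty}\la\nu\|f\|_{\cM},\qquad\|k_\nu*(ff')\|_{\cM}\la\nu\|f\|_{\cM}\|f'\|_{\cM}.
\end{equation}
The first bound follows from translation invariance. For the other two let $f,f'$ have norm one. On any ball of radius $r$ we have $\int|f|\la r^2$ and $\int|ff'|\leq r$. Summing over dyadic annuli gives $|k_\nu*f|\la\nu$ and $|k_\nu*(ff')|\la\nu^2$. The integral of $|k_\nu*(ff')|$ over the ball is $O(r)$, so that of its square is $O(\nu^2r)$. By Minkowski's inequality the first two bounds hold for $L^q_t$-valued functions as well.

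We measure waves in $X^\sigma$ and the curl-free part of the potential in $Y^\sigma$, where
\begin{align*}
\|w\|_{X^\sigma}&=\|w\|_{L^\infty H^\sigma}+\|\dot w\|_{L^\infty H^{\sigma-1}}+\|\Box w\|_{L^2H^{\sigma-1}},\\
\|w\|_{Y^\sigma}&=\sum_\lambda\lambda^\sigma\|w_\lambda\|_{\cM_\infty}+\|\dot w\|_{L^\infty H^{\sigma-1/2}}.
\end{align*}
Only finitely many values of $\sigma$ will occur. We need the following linear estimates:
\begin{align}
\|w\|_{X^\sigma}&\la\|w(t_0)\|_{H^\sigma}+\|\dot w(t_0)\|_{H^{\sigma-1}}+\|\Box w\|_{L^2H^{\sigma-1}},\label{energy}\\
\|(1-\Delta)^{1/4}w\|_{L^4L^4}&\la\|w\|_{X^1},\label{strichartz}\\
\|\partial_{t,x}w\|_{\cM_2}+\|w\|_{L^\infty_xL^2_t}&\la\|w\|_{X^1},\label{morawetz}\\
\|\d w\wedge\d v\|_{L^2L^2}&\la\|w\|_{X^2}\|v\|_{X^1}.\label{null}
\end{align}
The first is the energy inequality. The second, in which $\Delta$ is the flat Laplacian, is the local in time $L^4$ Strichartz estimate for smooth time-dependent coefficients \cite{Kap,Tataru}. The last two are proved in the appendix.

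For each $\lambda$ put
\[ [w]_\lambda=\|w_\lambda\|_{L^\infty L^2}+\lambda^{-1/2}\|w_\lambda\|_{L^4L^4}+\|w_\lambda\|_{\cM_2}+\lambda^{-1}\|\dot w_\lambda\|_{\cM_2}+\lambda^{-1/2}\|w_\lambda\|_{\cM_\infty}. \]

\begin{lemma}\label{lem:spaces}
Let $Z$ be $X$ or $Y$.
\begin{enumerate}[(i)]
\item An operator of order $n$ is bounded from $Z^\sigma$ to $Z^{\sigma-n}$.
\item One has $\sum_\lambda\lambda^{2s-2}\|w_\lambda\|_{X^1}^2\la\|w\|_{X^s}^2$ and $\sum_\lambda\lambda^{2s}[w]_\lambda^2\la\|w\|_{Z^s}^2$.
\item One has $\|\cI w\|_{Y^s}\la\|w\|_{Z^s}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) For $X$ use the identity $\Box Sw=S\Box w+2\dot S\dot w+\ddot Sw-[h^{ij}\partial_i\partial_j,S]w$, in which the commutator has order $n+1$. For $Y$, let $\tilde P_\lambda$ be an enlarged projection with $\tilde P_\lambda P_\lambda=P_\lambda$. For any fixed $l$, the kernel of $P_\nu S(t)\tilde P_\lambda$ is bounded uniformly in $t$ by $C\lambda^n\min(\nu/\lambda,\lambda/\nu)^lk_\nu(x-x')$. With \eqref{morrey} this controls the sum in the norm. The other term is controlled by $\partial_t(Sw)=\dot Sw+S\dot w$.

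(ii) By \eqref{energy} the $X^1$ norm is uniformly equivalent to a Hilbert norm. Applying (i) to $\sum_\lambda\pm\lambda^{s-1}P_\lambda$ and averaging over the signs gives the first inequality. For $Z=X$ it remains to see that $[w]_\lambda\la\lambda^{-1}\|w_\lambda\|_{X^1}$. For the first four terms this follows from \eqref{strichartz} and \eqref{morawetz}, since $\|w_\lambda\|_{\cM_2}\la\lambda^{-1}\|\d w_\lambda\|_{\cM_2}$ for $\lambda>1$ by \eqref{morrey}; the case $\lambda=1$ follows from Bernstein's inequality. For the fifth use $\|w_\lambda(t_0)\|_{L^3}\la\lambda^{1/2}\|w_\lambda(t_0)\|_{L^2}$ and
\begin{equation}\label{suptime}
\|z\|_{\cM_\infty}^2\leq\|z(t_0)\|_{\cM}^2+2\|z\|_{\cM_2}\|\dot z\|_{\cM_2}.
\end{equation}
For $Z=Y$, \eqref{morrey} gives $\|w_\lambda\|_{L^\infty L^\infty}\la\lambda\|w_\lambda\|_{\cM_\infty}$. Hence every term of $[w]_\lambda$ except the fourth is $O(\|w_\lambda\|_{\cM_\infty})$. The fourth is $O(\lambda^{-1/2}\|\dot w_\lambda\|_{L^2L^2})$, which is also acceptable.

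(iii) The case $Z=Y$ is immediate. For $Z=X$ let $S=(1-h^{ij}\partial_i\partial_j)^{-1}$, which exists by \eqref{flat} and gains two derivatives, as does $\dot S$. Since $w=S(w+\Box w-\ddot w)$,
\[ z:=\cI w=\cI\big(Sw+S\Box w+\dot S\dot w\big)-S\dot w\big|_{t_0}^t . \]
Normalize $\|w\|_{X^s}=1$. Then $z$ is bounded in $L^\infty H^{s+1}$, so $\|z_\lambda\|_{\cM_2}\la\lambda^{-s-1/2}$. By (ii), $\|\dot z_\lambda\|_{\cM_2}\la\lambda^{-s}$. Now \eqref{suptime} gives $\lambda^s\|z_\lambda\|_{\cM_\infty}\la\lambda^{-1/4}$, which is summable. Finally $\dot z=w$ is bounded in $L^\infty H^s$.
\end{proof}

\subsection{The Quadratic Terms}

\begin{lemma}\label{lem:bilinear}
Let each of $Z$, $\tilde Z$ be $X$ or $Y$, and put $Q=\|u\|_{Z^1}\|v\|_{\tilde Z^s}+\|u\|_{Z^s}\|v\|_{\tilde Z^1}$. Then
\begin{enumerate}[(i)]
\item $\|u\,\d v\|_{L^2H^{s-1}}\la Q$ if at least one of $Z$, $\tilde Z$ is $Y$;
\item $\|\Pi(u\,\d v)\|_{L^2H^{s-1}}\la Q$;
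\item $\|u^j\partial_jv\|_{L^2H^{s-1}}\la Q$ if $u$ is a vector field with $\partial_ju^j=0$;
\item $\|\cI(u\dot v)\|_{Y^{s-1}}\la Q$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $\lambda<16\mu$, then $u_\mu\d v_\lambda$ has frequency $O(\mu)$. Since $s\geq1$, placing both factors in $L^4L^4$ gives
\begin{equation}\label{highlow}
\|u_\mu\,\d v_\lambda\|_{L^2H^{s-1}}\la(\lambda/\mu)^{1/2}\,\mu^s[u]_\mu\,\lambda[v]_\lambda .
\end{equation}
By Schur's test and Lemma \ref{lem:spaces}(ii), these terms sum to $O(Q)$. In (i)--(iii) we may therefore replace $u\,\d v$ by $\sum_\lambda u_{\ll\lambda}\d v_\lambda$. The terms of this sum have frequency comparable to $\lambda$, so their norms may be square summed.

(i) If $Z=Y$, then $\|u_{\ll\lambda}\|_{L^\infty L^\infty}\la\|u\|_{Y^1}$ by \eqref{morrey}, and we put $\d v_\lambda$ in $L^2L^2$. If $Z=X$ and $\tilde Z=Y$, then by \eqref{morawetz}
\[ \|u_{\ll\lambda}\d v_\lambda\|_{L^2L^2}\leq\|u_{\ll\lambda}\|_{L^\infty_xL^2_t}\|\d v_\lambda\|_{L^2_xL^\infty_t}\la\|u\|_{X^1}\,\lambda\|v_\lambda\|_{\cM_\infty}. \]

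(ii) As $\Pi\d=0$, we have $\Pi(u_{\ll\lambda}\d v_\lambda)=-\Pi(v_\lambda\,\d u_{\ll\lambda})$. Now use \eqref{highlow} with $u$ and $v$ exchanged.

(iii) By (i) we may assume $Z=\tilde Z=X$. Write $u_{\ll\lambda}=\bar u(t)+\operatorname{curl}\Theta$, where $\bar u$ is the spatial mean and $\Theta=(-\Delta)^{-1}\operatorname{curl}u_{\ll\lambda}$ is formed with the flat metric. By Lemma \ref{lem:spaces}(i), $|\bar u|+\|\Theta\|_{X^2}\la\|u\|_{X^1}$. The function $(\operatorname{curl}\Theta)^j\partial_jv_\lambda$ is a sum of components of the forms $\d\Theta_l\wedge\d v_\lambda$. So \eqref{null} gives
\[ \|u^j_{\ll\lambda}\partial_jv_\lambda\|_{L^2L^2}\la\|u\|_{X^1}\|v_\lambda\|_{X^1}, \]
and we conclude by Lemma \ref{lem:spaces}(ii).

(iv) The bound for $u\dot v$ in $L^\infty H^{s-3/2}$ is \eqref{prod2}. Put $z^{\mu,\lambda}=\cI(u_\mu\dot v_\lambda)$ and $c_{\mu\lambda}=\sum_\nu\nu^{s-1}\|P_\nu z^{\mu,\lambda}\|_{\cM_\infty}$. We must show that $\sum c_{\mu\lambda}\la Q$. At each point $x$,
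\begin{equation}\label{cs}
\sup_t|z^{\mu,\lambda}|\leq\|u_\mu\|_{L^2_t}\|\dot v_\lambda\|_{L^2_t}.
\end{equation}
If $\lambda\ll\mu$, only $\nu$ comparable to $\mu$ contribute. The second bound in \eqref{morrey} gives $\|\dot v_\lambda\|_{L^\infty_xL^2_t}\la\lambda^2[v]_\lambda$, so
\[ c_{\mu\lambda}\la(\lambda/\mu)\,\mu^s[u]_\mu\,\lambda[v]_\lambda . \]
If $\lambda$ and $\mu$ are comparable, \eqref{cs} and the third bound in \eqref{morrey} give
\[ c_{\mu\lambda}\la\sum_{\nu\la\mu}\nu^s[u]_\mu\,\lambda[v]_\lambda\la\mu^s[u]_\mu\,\lambda[v]_\lambda . \]
If $\mu\ll\lambda$, we integrate by parts: $z^{\mu,\lambda}=u_\mu v_\lambda|_{t_0}^t-\cI(v_\lambda\dot u_\mu)$. The integral falls under the first case, with $u$ and $v$ exchanged. The boundary terms contribute at most a multiple of
\[ \lambda^{s-1}\|u_\mu\|_{L^\infty L^\infty}\|v_\lambda\|_{\cM_\infty}\la(\mu/\lambda)^{1/2}\,\mu[u]_\mu\,\lambda^s[v]_\lambda . \]
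In each case the sum is $O(Q)$, by Schur's test and Lemma \ref{lem:spaces}(ii).
\end{proof}

\section{Local Existence and Uniqueness}\label{sec:local}

\subsection{Small Smooth Solutions}

We first solve \eqref{evol} without the constraint, but require that $\rho$ be small in $H^1$. For data on $\T^3$ put
\[ \dist_s(\bw,\bw')=\|\bw-\bw'\|_{\cH^s}+\|\rho(\bw)-\rho(\bw')\|_{H^s},\qquad|\bw|_s=\dist_s(\bw,0). \]

\begin{proposition}\label{prop:smooth}
There is $\epsilon_1>0$ with the following property. If $t_0\in J$ and $\bw$ is smooth with $|\bw|_1<\epsilon_1$, then the smooth solution of \eqref{evol} with $\bu(t_0)=\bw$ exists on $J$. Any two such solutions satisfy
\begin{equation}\label{lip}
\sup_{t\in J}\dist_s(\bu(t),\bu'(t))\leq C\dist_s(\bw,\bw'),
\end{equation}
where $C$ depends on the data only through an upper bound for $|\bw|_s+|\bw'|_s$.
\end{proposition}

\begin{proof}
\emph{Step 1: the initial gauge.} At time $t_0$ we look for $U=\exp\Lambda$ such that the potential of $U\cdot\bw$ is divergence-free. It is enough to solve
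\[ \Lambda=L^{-1}\dv\Big(A+\sum_{n\geq1}(\operatorname{ad}\Lambda)^n\Big(\frac A{n!}-\frac{\d\Lambda}{(n+1)!}\Big)\Big). \]
Let $a_s=\|\Lambda\|_{H^{s+1}}+\|A\|_{H^s}$ and suppose $a_1\leq1$. By \eqref{prod1} the series is $O(a_1a_s)$ in $H^s$. For two pairs $(\Lambda,A)$ with norms at most $a_s$, whose difference has norms $\delta a_s$, the two series differ by $O(a_1\,\delta a_s+a_s\,\delta a_1)$. So for small $\epsilon_1$ iteration gives a solution with $\|\Lambda\|_{H^{s+1}}\la\|A\|_{H^s}$, and $A\mapsto\Lambda$ is Lipschitz from bounded subsets of $H^s$ to $H^{s+1}$. The map $U\in H^4$ solves a semilinear elliptic system with smooth coefficients, so it is smooth.

The action of $\exp(\pm\Lambda)$ on pairs $(\bw,\rho)\in\cH^s\times H^s$ is jointly Lipschitz on bounded sets, with $\Lambda$ measured in $H^{s+1}$. By (F3) it therefore suffices to treat data with $\dv A(t_0)=0$.

\emph{Step 2: the equations.} Put $\psi=\dv A$ and split
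\[ A=b+y,\qquad b=\Pi A,\qquad y=\d L^{-1}\psi . \]
Since $\dot\psi=\partial_i(\dot\gamma^{ij}A_j)+\partial_iE^i$ and $\rho$ is conserved,
\begin{equation}\label{psi}
\psi=(t-t_0)\rho(\bw)+\partial_i\,\cI(\dot\gamma^{ij}A_j)-\cI\big([\gamma^{ij}A_i,\dot A_j]+\cJ(\sqrt h\,\phi,\dot\phi)\big).
\end{equation}
Let $\d^*$ be the codifferential of $h$. The equation for $A$ reads $\ddot A+\d^*\d A=\mathcal F-\gamma^{-1}\dot\gamma\dot A$, with
\[ \mathcal F_i=2[A^j,\partial_jA_i]+[\psi/\sqrt h,A_i]-[A^j,\partial_iA_j]-\cJ(\phi,\partial_i\phi)+\mathcal P . \]
Here and below $\mathcal P$ stands for quadratic and cubic terms in $(A,\phi)$ which contain no derivatives. We have $\Pi\d^*\d A=\d^*\d A=(\d^*\d+\d\d^*)b$ and $\ddot b=\Pi\ddot A+2\dot\Pi\dot A+\ddot\Pi A$. Hence
\begin{equation}\label{waves}
\Box b=\Pi\mathcal F+\ell,\qquad\Box\phi=2A^j\partial_j\phi+(\psi/\sqrt h)\phi+\mathcal P+\ell,
\end{equation}
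where $\ell$ stands for linear terms with $\|\ell\|_{H^{s-1}}\la\epsilon_0\|\bu\|_{\cH^s}$.

\emph{Step 3: the estimates.} On an interval $I\ni t_0$ on which the solution exists, let
\[ \mathsf N_s=\|b\|_{X^s}+\|\phi\|_{X^s}+\|y\|_{Y^s}. \]
This controls $\|\bu\|_{L^\infty\cH^s}$. We claim that
\begin{equation}\label{apriori}
\mathsf N_s\la|\bw|_s+(\epsilon_0+\mathsf N_1+\mathsf N_1^2)\,\mathsf N_s .
\end{equation}
By Lemma \ref{lem:spaces}(i), metric coefficients may be absorbed into any factor, and $\|y\|_{Y^s}\la\|\psi\|_{Y^{s-1}}$. In $Y^{s-1}$ the first term of \eqref{psi} is $O(\|\rho(\bw)\|_{H^s})$, by Bernstein's inequality. The second is $O(\epsilon_0\mathsf N_s)$ by Lemma \ref{lem:spaces}(iii), and the third is $O(\mathsf N_1\mathsf N_s)$ by Lemma \ref{lem:bilinear}(iv).

By \eqref{energy} it remains to bound the right-hand sides of \eqref{waves} in $L^2H^{s-1}$. In the terms containing $A^j\partial_j$, write $\sqrt h\,A^j=\gamma^{ij}b_i+\gamma^{ij}y_i$. The first summand has zero flat divergence and is covered by Lemma \ref{lem:bilinear}(iii). The second is covered by part (i) of that lemma, as are the terms containing $\psi=\partial_i(\gamma^{ij}y_j)$. The terms $\Pi[A^j,\d A_j]$ and $\Pi\cJ(\phi,\d\phi)$ are covered by part (ii), and $\mathcal P$ by \eqref{prod3}. This proves \eqref{apriori}.

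The quantity $\mathsf N_1$ is continuous in the endpoints of $I$. For $I=\{t_0\}$ it is $O(|\bw|_1)$, because $y(t_0)=0$ and $\|\dot\psi(t_0)\|_{H^{-1/2}}\la|\bw|_1$ by \eqref{psi} and \eqref{prod2}. For small $\epsilon_0$ and $\epsilon_1$ a continuity argument gives $\mathsf N_1\la|\bw|_1$, and then \eqref{apriori} gives $\mathsf N_s\la|\bw|_s$. Taking $s=3$ and using (F1), we see that the solution exists on $J$.

For two solutions let $\delta\mathsf N_s$ be the same norm of $(b-b',\phi-\phi',y-y')$. Every term in \eqref{psi} and \eqref{waves} is multilinear, and $\dv(b-b')=0$. The same estimates therefore give
\[ \delta\mathsf N_s\la\dist_s(\bw,\bw')+(\epsilon_0+\epsilon_1)\,\delta\mathsf N_s+(|\bw|_s+|\bw'|_s)\,\delta\mathsf N_1 . \]
Using this first with $s=1$ and then for general $s$, and recalling that $\rho$ is conserved, we obtain \eqref{lip}.
\end{proof}

\subsection{Repairing the Constraint}

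Cutting off $\cH^s$ data creates an error $\rho\in H^{s-2}$, whereas Proposition \ref{prop:smooth} needs $\rho\in H^s$. The next lemma supplies the two missing derivatives. It replaces the exact solution of the constraint used in \cite{OT}.

\begin{lemma}\label{lem:repair}
For $A\in H^s(\T^3)$ there are linear operators $T_A:H^{s-2}\to H^{s-1}$ and $R_A:H^{s-2}\to H^s$, which are continuous polynomials in $A$, such that
\[ \D_i(T_Af)^i=f-R_Af,\qquad\supp T_Af\subset\supp f+B_\eta . \]
Moreover $T_A:H^{-2}\to H^{-1}$ is a continuous polynomial in $A\in H^1$.
\end{lemma}

\begin{proof}
Multiply the gradient of the fundamental solution of $\Delta$ on $\R^3$ by a function in $C_c^\infty(B_{\eta/5})$ which equals $1$ near the origin, and let $T$ be convolution with the result. Then $T$ gains one derivative, and $f\mapsto f-\partial_i(Tf)^i$ is convolution with a smooth function. Set
\[ S_Af=f-\partial_i(Tf)^i-[A_i,(Tf)^i],\qquad T_A=T\sum_{n=0}^4S_A^n,\qquad R_A=S_A^5 . \]
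The identity follows by telescoping, and the support property is clear. By the product rule, $S_A$ maps each space in the chain
\[ H^{s-2}\supset H^{s-3/2}\supset H^{s-1}\supset H^{s-1/2}\supset H^{s-1/4}\supset H^s \]
to the next, with norm $O(1+\|A\|_{H^s})$. Since $H^1\cdot H^{-1}\subset H^{-2}$, it is also bounded on $H^{-2}$ with norm $O(1+\|A\|_{H^1})$.
\end{proof}

For $\bw=(A,\phi,E,\pi)\in\cH^s(\T^3)$ define
\[ \mathcal E\bw=(A,\phi,E-T_A\rho(\bw),\pi),\qquad\text{so that}\qquad\rho(\mathcal E\bw)=R_A\rho(\bw). \]
The map $\mathcal E$ fixes $0$, preserves smoothness, and is Lipschitz from bounded subsets of $\cH^s$ to the metric $\dist_s$. Now let $\bw\in\cH^s$ be small in $\cH^1$, let $\tau\in J$, and choose smooth $\bw_n\to\bw$ in $\cH^s$. By Proposition \ref{prop:smooth}, the solutions with data $\mathcal E\bw_n$ at time $\tau$ converge in $C(J;\cH^s)$. We denote the limit, which does not depend on the sequence, by $\Phi_\tau\bw$. It solves \eqref{evol}, equals $\mathcal E\bw$ at time $\tau$, and has time-independent $\rho$. The map $\Phi_\tau$ is Lipschitz on $\cH^s$-bounded subsets of its domain.

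\subsection{Stability in a Weak Norm}

Consider the cone
\[ \Gamma=\{(t,x):t\geq0,\ |x|+(1+\eta)t<1-4\eta\}, \]
with time slices $\Gamma_t$. It contains the causal past in $\{t\geq0\}$ of each of its points. Fix $\chi\in C_c^\infty(B_1)$ equal to $1$ on $B_{1-\eta}$, and $\chi_1\in C_c^\infty(B_{1-2\eta})$ equal to $1$ on $B_{1-3\eta}$.

\begin{lemma}\label{lem:weak}
There is $\epsilon_2>0$ with the following property. Let $\bu,\bu'$ be smooth solutions of \eqref{evol} with $|\bu(t)|_1,|\bu'(t)|_1\leq\epsilon_2$ on $J$. Let $0\leq\tau\leq t_1\leq1$, and let $\ba=(0,0,a_E,a_\pi)$ be smooth and compactly supported in $\Gamma_{t_1}$. Then
\begin{equation}\label{weak}
\big|\Omega\big(\bu'(t_1)-\bu(t_1),\ba\big)\big|\leq C_{\ba}\,\big\|\chi_1\big(\bu'(\tau)-\bu(\tau)\big)\big\|_{\cH^0},
\end{equation}
where $C_{\ba}$ is independent of $\bu$, $\bu'$ and $\tau$.
\end{lemma}

\begin{proof}
We first join the data $\bw=\bu(\tau)$ and $\bw'=\bu'(\tau)$ by a path on which $\rho$ stays small in $H^1$. For $0\leq\theta\leq1$ let $\bar\bw_\theta=(1-\theta)\bw+\theta\bw'$, with potential $A_\theta$, and put
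\[ \beta=[A'_i-A_i,E'^i-E^i]+\cJ(\phi'-\phi,\pi'-\pi),\qquad\bw_\theta=\bar\bw_\theta+\theta(1-\theta)\,(0,0,T_{A_\theta}\beta,0). \]
Since $\rho$ is quadratic, $\rho(\bar\bw_\theta)=(1-\theta)\rho(\bw)+\theta\rho(\bw')-\theta(1-\theta)\beta$. Hence
\[ \rho(\bw_\theta)=(1-\theta)\rho(\bw)+\theta\rho(\bw')-\theta(1-\theta)R_{A_\theta}\beta . \]
As $\|\beta\|_{H^{-1}}\la\epsilon_2^2$, Lemma \ref{lem:repair} gives $|\bw_\theta|_1\la\epsilon_2$.

Let $\delta=\|\chi_1(\bw'-\bw)\|_{\cH^0}$. Then $\|\chi_1\beta\|_{H^{-2}}\la\|\chi_1\beta\|_{L^1}\la\delta$. By the support property of $T_{A_\theta}$, on $B_{1-4\eta}$ we have
\begin{equation}\label{tangent}
\partial_\theta\bw_\theta=\chi_1(\bw'-\bw)+\big(0,0,\partial_\theta\big(\theta(1-\theta)T_{A_\theta}\big)(\chi_1\beta),0\big).
\end{equation}
By the last assertion of Lemma \ref{lem:repair}, the right-hand side is $O(\delta)$ in $\cH^0(\T^3)$.

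Let $\bu_\theta$ be the smooth solution with data $\bw_\theta$ at time $\tau$. If $\epsilon_2$ is small, it exists on $J$ and $|\bu_\theta(t_1)|_1<\epsilon_1$. Let $\boldsymbol\zeta_\theta$ be the derivative at $\kappa=0$ of the solution with data $\bu_\theta(t_1)+\kappa\ba$ at time $t_1$. Adding $\kappa\ba$ changes $\rho$ by $\kappa(\D_ia_E^i+\cJ(\phi,a_\pi))$, whose $H^1$ norm is at most $C_{\ba}|\kappa|$. So \eqref{lip} gives $\|\boldsymbol\zeta_\theta(\tau)\|_{\cH^1}\leq C_{\ba}$. By (F1), $\boldsymbol\zeta_\theta(\tau)$ is supported in $\Gamma_\tau\subset B_{1-4\eta}$. Both $\partial_\theta\bu_\theta$ and $\boldsymbol\zeta_\theta$ solve the equations linearized at $\bu_\theta$, so (F2) and \eqref{tangent} give
\[ |\Omega(\partial_\theta\bu_\theta(t_1),\ba)|=|\Omega(\partial_\theta\bw_\theta,\boldsymbol\zeta_\theta(\tau))|\la C_{\ba}\,\delta . \]
Here we used that $\Omega$ is bounded on $\cH^0\times\cH^1$. Integrating in $\theta$ proves \eqref{weak}.
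\end{proof}

\begin{theorem}\label{thm:local}
There is $\epsilon>0$ with the following property. Let $\bw\in\cH^s(B_1)$ satisfy $\rho(\bw)=0$ and $\|\bw\|_{\cH^1(B_1)}<\epsilon$.
\begin{enumerate}[(i)]
\item The field $\Phi_0(\chi\bw)\in C(J;\cH^s(\T^3))$ is an $\cH^s$ solution on $\Gamma$, with data $\bw$ on $\Gamma_0$. It is a limit in $C(J;\cH^1)$ of smooth solutions of \eqref{evol}, and is Lipschitz in $\bw$ on bounded subsets of $\cH^s(B_1)$.
\item If $\bu$ is a weak solution with $\|\bu\|_{L^\infty(J;\cH^1(B_1))}<\epsilon$ and $\bu(0)=\bw$, then $\bu=\Phi_0(\chi\bw)$ on $\Gamma$.
\end{enumerate}
\end{theorem}

\begin{proof}
Since $\rho(\chi\bw)=0$ on $B_{1-\eta}$, we have $\mathcal E(\chi\bw)=\bw$ on $B_{1-2\eta}$. The constraint thus holds on this ball initially, and hence for all times. The rest of (i) was shown in the construction of $\Phi_0$.

For (ii) we restart the flow from $\bu$ at every time. Put $\bv^\tau=\Phi_\tau(\chi\bu(\tau))$. As above,
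\begin{equation}\label{restart}
\bv^\tau(\tau)=\bu(\tau)\quad\text{on }B_{1-2\eta}.
\end{equation}
Fix $t_1$ and $\ba$ as in Lemma \ref{lem:weak}, and let $f(\tau)=\Omega(\bv^\tau(t_1),\ba)$ for $0\leq\tau\leq t_1$. If $\epsilon$ is small, the smooth solutions approximating $\bv^\tau$ satisfy the hypotheses of that lemma, and \eqref{weak} passes to the limit. For $\tau<\tau'\leq t_1$ we apply it to $\bv^\tau$ and $\bv^{\tau'}$ at time $\tau'$. Using \eqref{restart} at both $\tau$ and $\tau'$, we find
\begin{align*}
|f(\tau')-f(\tau)|&\leq C_{\ba}\big\|\chi_1\big(\bu(\tau')-\bv^\tau(\tau')\big)\big\|_{\cH^0}\\
&\leq C_{\ba}\int_\tau^{\tau'}\big\|\chi_1\Xi(t,\bu(t))-\chi_1\Xi(t,\bv^\tau(t))\big\|_{\cH^0}\,\d t .
\end{align*}
The integrand is uniformly bounded, so $f$ is Lipschitz. Since $\bv^\tau$ is continuous in $\cH^1$ and $\Xi$ is a local operator, \eqref{restart} shows that $\chi_1\Xi(t,\bv^\tau(t))\to\chi_1\Xi(\tau,\bu(\tau))$ in $\cH^0$ as $t\to\tau$. So the integral is $o(\tau'-\tau)$ whenever $\tau$ is a Lebesgue point of $t\mapsto\chi_1\Xi(t,\bu(t))\in\cH^0$. Thus $f'=0$ almost everywhere, and
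\[ \Omega(\bv^0(t_1),\ba)=f(0)=f(t_1)=\Omega(\bu(t_1),\ba). \]
As $t_1$ and $\ba$ are arbitrary, $\bu$ and $\bv^0$ have the same components $(A,\phi)$ on $\Gamma$. By \eqref{evol} they have the same components $(E,\pi)$ as well.
\end{proof}

\section{Global Existence on Globally Hyperbolic Spacetimes}\label{sec:global}

We return to $M$, fix $s\geq1$, and use the preceding sections with $s_0=s$. By time reversal it is enough to work on $M^+$, and topological notions are relative to $M^+$. For $q\in M^+$ put $K(q)=J^-(q)\cap M^+$. This set is compact by global hyperbolicity.

\subsection{Rescaled Cones}

Let $p\in M^+$ and $0<\eta<\frac1{10}$. Choose a local trivialization, and coordinates on $\Sigma$ with $x(p)=0$ and $h_{ij}(p)=\delta_{ij}$. For small $r>0$ put
\[ t_r=t(p)-(1-5\eta)r\quad\text{if }t(p)>0,\qquad t_r=0\quad\text{if }t(p)=0 . \]
The rescaled field
\[ \bu^r(t,x)=(rA,\,r\phi,\,r^2E,\,r^2\pi)(t_r+rt,rx) \]
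solves the equations with metric $h_{ij}(t_r+rt,rx)$, mass term $r^2m(t_r+rt,rx)$, and the same $V$. Using a fixed cutoff on $B_2\setminus B_1$, we interpolate these coefficients to $\delta_{ij}$ and $0$, and regard them as defined on $J\times\T^3$. They satisfy \eqref{flat} for all small $r$, so Theorem \ref{thm:local} applies with $\epsilon$ independent of $r$. For a fixed ball $B$ centred at $0$, the embedding $H^1(B)\subset L^6(B)$ gives
\begin{equation}\label{scaling}
\|\bu^r(t)\|_{\cH^1(B_1)}\leq C_B\,r^{1/2}\|\bu(t_r+rt)\|_{\cH^1(B)}.
\end{equation}

Let $\Gamma_r(p)$ and $\cB_r(p)$ be the images in $M^+$ of $\Gamma$ and $\{0\}\times\overline{B_1}$ under $(t,x)\mapsto(t_r+rt,rx)$. Since $(1+\eta)(1-5\eta)<1-4\eta$, the cone $\Gamma_r(p)$ is a neighbourhood of $p$. If $t(p)>0$, the balls $\cB_r(p)$ sweep out a cone with vertex $p$ which is slightly wider than the past lightcone. The following lemma provides room for this.

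\begin{lemma}\label{lem:first}
Let $\cG\subset\cU\subset M^+$ be open. Suppose that $K(q)\subset\cU$, that $K(q)\cap\Sigma_0\subset\cG$, and that $q\notin\cG$. Then there are $p\in\cU\setminus\cG$ with $t(p)>0$, and $\eta\in(0,\frac1{10})$, such that $\cB_r(p)\subset\cG$ for all small $r$.
\end{lemma}

\begin{proof}
Choose an open set $\cU'\supset K(q)$ with compact closure in $\cU$, such that $\cU'\cap\Sigma_0\subset\cG$. For $c>1$ let $K_c(q)$ be the set of points of $M^+$ reached from $q$ by past-directed Lipschitz curves $t\mapsto(t,x(t))$ with $|\dot x|_{h}\leq c$. If $c$ is close to $1$, none of these curves meets $\partial\cU'$. Otherwise we could stop such curves at their first meeting and let $c\to1$, and the Arzel\`a--Ascoli theorem would give a causal curve from $q$ to $\partial\cU'$. Fix such a $c$. Then $K_c(q)\subset\cU'$, and the same theorem shows that $K_c(q)$ is compact.

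Let $p$ minimize $t$ on the non-empty compact set $K_c(q)\setminus\cG$. Then $t(p)>0$ and $K_c(p)\setminus\{p\}\subset\cG$. Choose $\eta$ with $(1-5\eta)^{-1}<c$. For small $r$, straight lines from $p$ show that $\cB_r(p)\subset K_c(p)\setminus\{p\}$.
\end{proof}

\begin{proposition}\label{prop:unique}
Let $\cU$ be an open neighbourhood of $K(q)$. Two weak solutions on $\cU$ whose data agree near $K(q)\cap\Sigma_0$ agree near $q$.
\end{proposition}

\begin{proof}
Let $\cG$ be the largest open subset of $\cU$ on which the solutions agree. For any $p\in\cU$ and any $\eta$, both rescaled solutions satisfy the smallness condition of Theorem \ref{thm:local}(ii) once $r$ is small, by \eqref{scaling}. So $p\in\cG$ if they agree on $\cB_r(p)$ for all small $r$. This shows first that $K(q)\cap\Sigma_0\subset\cG$, and then, by Lemma \ref{lem:first}, that $q\in\cG$.
\end{proof}

The same statement holds with any $\Sigma_t$ as the initial surface.

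\subsection{Continuation}

We use Uhlenbeck's lemma in the following form \cite[Theorem 1.3, with $n=3$ and $p=2$]{Uhl}. If $A\in H^1(B_1)$ and $\|F\|_{L^2(B_1)}$ is sufficiently small, then there is $U\in H^2(B_1;\mathrm G)$ such that
\begin{equation}\label{uhl}
\|UAU^{-1}-\d U\,U^{-1}\|_{H^1(B_1)}\la\|F\|_{L^2(B_1)}.
\end{equation}

\begin{theorem}\label{thm:main}
Let $(M,g)$ be a smooth globally hyperbolic four dimensional spacetime with a smooth spacelike Cauchy surface $\Sigma$, and let $\mathrm G$, $P$, $W$, $V$ and $m$ be as in Section \ref{sec:YMH}. Let $s\geq1$, and let $\bw\in\cH^s_{\mathrm{loc}}(\Sigma)$ satisfy the constraint \eqref{gauss}.
\begin{enumerate}[(i)]
\item The Yang--Mills--Higgs equations have a global solution $\bu$ in temporal gauge with $\bu(0)=\bw$ and
\[ (A,\phi)\in C(\R;H^s_{\mathrm{loc}}(\Sigma))\cap C^1(\R;H^{s-1}_{\mathrm{loc}}(\Sigma)). \]
It is smooth if $\bw$ is smooth.
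\item It is the only weak solution with these data, in the sense of Definition \ref{def:weak}. Near a point $q$ it depends only on the data near $(J^-(q)\cup J^+(q))\cap\Sigma$.
\item For every box $I\times B$ there are a relatively compact open set $\mathcal O\subset\Sigma$ and constants $\delta,C>0$ such that
\[ \|\bu'-\bu''\|_{C(I;\cH^s(B))}\leq C\|\bw'-\bw''\|_{\cH^s(\mathcal O)} \]
for all global $\cH^s$ solutions $\bu',\bu''$ whose data $\bw',\bw''$ lie within $\delta$ of $\bw$ in $\cH^s(\mathcal O)$.
\end{enumerate}
\end{theorem}

\begin{proof}
Part (ii) follows from Proposition \ref{prop:unique}.

(i) Call an open subset of $M^+$ a \emph{past set} if it contains $K(q)$ whenever it contains $q$. By Proposition \ref{prop:unique}, two $\cH^s$ solutions with data $\bw$ on past sets agree on the intersection. So there is a largest past set $\cG$ carrying such a solution $\bu$. By \eqref{scaling} and Theorem \ref{thm:local}(i), $\Sigma_0\subset\cG$. Suppose that $\cG\neq M^+$. Lemma \ref{lem:first}, with $\cU=M^+$, gives $p\notin\cG$, $\eta$ and $r_0$ such that $\cB_r(p)\subset\cG\cap\{t>0\}$ for $0<r\leq r_0$. We show that the rescaled data on $\cB_r(p)$ become small in a suitable gauge. The constants below may depend on $\bu$ and $p$, but not on $r$.

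By \eqref{scaling} and Theorem \ref{thm:local}, near each point of $\cG$ the solution is a limit in $C_t\cH^1$ of smooth solutions of \eqref{evol}. So the inequality (F4) holds for $\bu$ in distributions, with $\mathfrak e,\mathfrak p\in C_tL^1_{\mathrm{loc}}$. After decreasing $r_0$, the lateral boundary of the cone swept out by the balls $\cB_r(p)$ is spacelike, so the flux across it has the favourable sign. Gr\"onwall's inequality gives
\begin{equation}\label{coneenergy}
\sup_{0<r\leq r_0}\int_{\cB_r(p)}\mathfrak e\,\d x<\infty .
\end{equation}
Hence the curvature, the covariant derivative of the Higgs field, and the momenta of $\bu^r(0)$ are all $O(r^{1/2})$ in $L^2(B_1)$.

For the Higgs field itself let $n(r)=\|\phi(t_r,r\,\cdot)\|_{L^2(B_1)}$. Kato's inequality $|\partial_a|\phi||\leq|\D_a\phi|$ and \eqref{coneenergy} show that $n$ is locally Lipschitz, with $|n'(r)|\la r^{-3/2}$. So $n(r)\la r^{-1/2}$, and $\|\phi^r(0)\|_{L^2(B_1)}=rn(r)\la r^{1/2}$. By the inequalities of Kato and Sobolev, $\phi^r(0)$ obeys the same bound in $L^6(B_1)$.

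These bounds are gauge invariant. For small $r$, \eqref{uhl} gives $U$ such that the potential of $U\cdot\bu^r(0)$ is $O(r^{1/2})$ in $H^1(B_1)$. Since $H^2\subset C^0$, smooth $\mathrm G$-valued maps on $\overline{B_1}$ are dense in $H^2(B_1;\mathrm G)$, so we may take $U$ smooth. Using $\|\d\phi\|_{L^2}\la\|\D\phi\|_{L^2}+\|A\|_{L^3}\|\phi\|_{L^6}$ in the new gauge, we obtain
\[ U\cdot\bu^r(0)\in\cH^s(B_1),\qquad\|U\cdot\bu^r(0)\|_{\cH^1(B_1)}\la r^{1/2}. \]
Fix $r$ so small that Theorem \ref{thm:local}(i) applies. Undoing the time-independent transformation $U$ and the scaling, we get an $\cH^s$ solution on $\Gamma_r(p)$ with the same data as $\bu$ at time $t_r$. By Proposition \ref{prop:unique}, with initial surface $\Sigma_{t_r}$, it agrees with $\bu$ on $\Gamma_r(p)\cap\cG$. The base of $\Gamma_r(p)$ lies in $\cG$, so $\cG\cup\Gamma_r(p)$ is a past set carrying an $\cH^s$ solution. It contains $p$, which contradicts the maximality of $\cG$. Thus $\cG=M^+$.

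The solutions for $t\geq0$ and $t\leq0$ match continuously at $t=0$, and so solve the first order system \eqref{evol} across $\Sigma_0$. If $\bw$ is smooth, then by uniqueness $\bu$ is an $\cH^s$ solution for every $s$, and \eqref{evol} gives smoothness in time.

(iii) Now let $\cG$ be the open set of points of $M^+$ which have a box neighbourhood for which (iii) holds. By a finite covering it is enough to show that $\cG=M^+$. Suppose either that $p\in\Sigma_0$, or that $t(p)>0$ and $\cB_r(p)\subset\cG$ for all small $r$. By \eqref{scaling} we can fix a small $r$ with $\|\bu^r(0)\|_{\cH^1(B_1)}<\epsilon/2$. For a suitable $\mathcal O$, the restriction of $\bu'$ to $\cB_r(p)$ is Lipschitz in $\cH^s$ as a function of $\bw'$ near $\bw$ in $\cH^s(\mathcal O)$. This is trivial in the first case, and follows from the compactness of $\cB_r(p)$ in the second. So for small $\delta$, Theorem \ref{thm:local}(i) applies to the rescaled data of $\bu'$ and $\bu''$. By Proposition \ref{prop:unique} the resulting solutions coincide with $\bu'$ and $\bu''$ on $\Gamma_r(p)$, and hence $p\in\cG$. Lemma \ref{lem:first} now shows that $\cG=M^+$.
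\end{proof}

\begin{remark}
If $\Sigma$ is closed, the local spaces are the usual Sobolev spaces. The evolution between any two times is then a locally Lipschitz bijection of
\[ \mathcal D^s=\{\bw\in\cH^s(\Sigma):\rho(\bw)=0\}, \]
with a locally Lipschitz inverse.
\end{remark}

\section{Asymptotics}\label{sec:asymptotics}

In this section the coupling is conformal, so that $m=R/6$ in every conformal frame. We combine Theorem \ref{thm:main} with the conformal method, as used in \cite{CBC,Tau}.

\subsection{Asymptotically de Sitter Spacetimes}

Let $\Sigma$ be closed, and let $g=\d\tau^2-h_\tau$ be a smooth metric on $[\tau_-,\tau_+]\times\Sigma$. Let $\omega$ be a smooth function which is positive in the interior and vanishes to first order on $\mathscr I^\pm=\{\tau=\tau_\pm\}$. The physical spacetime is the interior, with metric $\tilde g=\omega^{-2}g$. De Sitter space $\tilde g=\d\alpha^2-(\cosh^2\alpha)\,h_{\mathbb S^3}$ is of this form, with $\omega=\cos\tau=1/\cosh\alpha$. To a temporal gauge field $(\tilde A,\tilde\phi)$ we associate $(A,\phi)=(\tilde A,\omega^{-1}\tilde\phi)$, and the corresponding $\bu$ formed with $g$.

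\begin{corollary}\label{cor:dS}
For every weak solution on the physical spacetime, $\bu(\tau)$ converges in $\cH^1(\Sigma)$ to limits $\bu_\pm\in\mathcal D^1$ as $\tau\to\tau_\pm$. Each element of $\mathcal D^1$ is the past limit of exactly one weak solution, and the future limit of exactly one. For every $s\geq1$ the scattering operator $\bu_-\mapsto\bu_+$ is a bijection of $\mathcal D^s$, and both it and its inverse are locally Lipschitz. If the data lie in $\mathcal D^s$ with $s>3/2$, then $\omega^{-1}\tilde\phi$ and $\tilde A$ converge uniformly at $\mathscr I^\pm$, and
\[ |\tilde\phi|+|\tilde A|_{\omega^{-2}h}\leq C\omega . \]
On de Sitter space the right-hand side is $O(\e^{-|\alpha|})$.
\end{corollary}

\begin{proof}
Extend $h_\tau$ to a smooth family of metrics for $\tau\in\R$. The resulting spacetime is globally hyperbolic because $\Sigma$ is closed. By \eqref{conformal}, $\bu$ is a weak solution on $\tau_-<\tau<\tau_+$ with the smooth mass term $R/6$. By Proposition \ref{prop:unique} it is the restriction of the global solution with the same data on an intermediate slice. All assertions now follow from Theorem \ref{thm:main}, the embedding $H^s\subset C^0$ for $s>3/2$, and the identity $|\tilde A|_{\omega^{-2}h}=\omega|A|_h$.
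\end{proof}

\subsection{Minkowski Space}

Put $u_+=(1+(t-r)^2)^{1/2}$ and $v_+=(1+(t+r)^2)^{1/2}$. The coordinates $\tau\pm\zeta=2\arctan(t\pm r)$ embed Minkowski space conformally in the Einstein cylinder, with conformal factor $\omega=2/(u_+v_+)$.

\begin{corollary}\label{cor:Mink}
Suppose that the conformally rescaled data on $\{t=0\}$ extend to an element of $\mathcal D^s$ for the trivial bundle over $\mathbb S^3$, where $s\geq1$. Then in the gauge $A(\partial_\tau)=0$ there is a global solution on Minkowski space, whose rescaling extends through null infinity as an $\cH^s$ solution on the cylinder. If $s>3/2$, then for any unit vector $e$ tangent to the spheres of constant $t$ and $r$,
\[ |\phi|+|A(e)|\leq Cu_+^{-1}v_+^{-1},\qquad|A(\partial_t-\partial_r)|\leq Cu_+^{-2},\qquad|A(\partial_t+\partial_r)|\leq Cv_+^{-2}. \]
\end{corollary}

\begin{proof}
Apply Theorem \ref{thm:main} on the cylinder and use \eqref{conformal}. For $s>3/2$ the fields $\hat A$ and $\hat\phi$ are bounded on the compact closure of the image of Minkowski space. The rates follow from $\phi=\omega\hat\phi$, the fact that $e$ has length $\omega$ on the cylinder, and the identities
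\[ \partial_t-\partial_r=2u_+^{-2}(\partial_\tau-\partial_\zeta),\qquad\partial_t+\partial_r=2v_+^{-2}(\partial_\tau+\partial_\zeta). \qedhere \]
\end{proof}

\begin{remark}
The rates on de Sitter and Minkowski space are those obtained in \cite{Tau} for $s=2$. The condition $s>3/2$ is sharp for these uniform bounds: data with $E=0$ and $\pi=0$ satisfy the constraint, and $H^{3/2}$ contains unbounded functions. Corollary \ref{cor:Mink} lowers the regularity of the data but not their decay at spatial infinity. For pointwise estimates for more regular data with weaker spatial decay, see Wei, Yang and Yu \cite{WYY}.
\end{remark}

\appendix

\section{Two Estimates for the Linear Wave Equation}

\subsection{Local Energy Decay}

We prove \eqref{morawetz} with a standard Morawetz multiplier; compare \cite{MS}. Fix $x_0$, and cut $w$ off to $x_0+B_2$ without changing it on $x_0+B_1$. Introduce the coordinates $z=(h_{ij}(t,x_0))^{1/2}(x-x_0)$, and put $\varrho=|z|$. In the variables $(t,z)$,
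\[ \Box=\Box_0+\partial_ak^{ab}\partial_b+l^a\partial_a,\qquad\Box_0=\partial_t^2-\Delta_z, \]
where $k^{ab}$ is symmetric, $|k^{ab}|\la\varrho$, and $|\partial k^{ab}|+|l^a|\la1$. For $r>0$ let
\[ q=\frac1{\varrho+r},\qquad\mathcal Kw=q\,z^j\partial_jw+qw . \]
Hardy's inequality gives $\|\mathcal Kw\|_{L^2}\la\|\d w\|_{L^2}$, uniformly in $r$. Let $\nabla'$ be the angular gradient. Integration by parts yields
\[ \int\Box_0w\,\mathcal Kw\,\d z=\frac{\d}{\d t}\int\dot w\,\mathcal Kw\,\d z+\int\Big(\frac{rq^2}2|\partial_{t,z}w|^2+(q-rq^2)|\nabla'w|^2+\frac{rq^3}{\varrho}w^2\Big)\d z, \]
and $q-rq^2\geq0$.

In the integral of $\partial_a(k^{ab}\partial_bw)\mathcal Kw$ we move $\partial_a$ onto $\mathcal Kw$. We then write $k^{ab}\partial_bw\,\partial_j\partial_aw=\frac12k^{ab}\partial_j(\partial_aw\,\partial_bw)$ and integrate by parts once more. We have $|qz|\leq1$, $q+|\partial(qz)|\la\varrho^{-1}$ and $|\partial q|\leq\varrho^{-2}$. Since $|k^{ab}|\la\varrho$, all the resulting integrands, including those at the endpoints of $I$, are $O(|\partial_{t,z}w|^2+\varrho^{-2}w^2)$. The same is true of $l^a\partial_aw\,\mathcal Kw$. Multiplying $\Box w$ by $\mathcal Kw$ and using Hardy's inequality, we conclude that
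\[ \int_I\int_{\varrho\leq r}\big(r^{-1}|\partial_{t,z}w|^2+r^{-3}w^2\big)\,\d z\,\d t\la\|w\|_{X^1}^2 . \]
The first term gives the Morrey bound for small radii; for radii comparable to one or larger that bound is trivial. Letting $r\to0$ in the second term bounds $\int_I|w(t,x_0)|^2\,\d t$. \qed

\subsection{The Null Form Estimate}

We prove \eqref{null} by writing $w$ as a superposition of curved plane waves and using the flux of $v$ across their wave fronts, as in \cite{KR,KRS}. By a partition of unity we may work on $I\times\R^3$, with $v$ compactly supported and $h$ Euclidean outside $B_2$. Normalize $\|v\|_{X^1}=1$.

Let $C_*$ be the supremum of $\|\d w\wedge\d v\|_{L^2L^2}$ over all solutions of $\Box w=0$ whose data $(w_0,w_1)$ at some time $t_1\in I$ have norm at most one in $H^2\times H^1$. It is finite because $v$ is smooth. By Duhamel's formula, for general $w$ and any $t_1\in I$,
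\begin{equation}\label{duhamel}
\|\d w\wedge\d v\|_{L^2L^2}\leq C_*\big(\|w(t_1)\|_{H^2}+\|\dot w(t_1)\|_{H^1}+\|\Box w\|_{L^1H^1}\big).
\end{equation}
So it is enough to show that $C_*\la1$. Data with frequencies in $|\xi|\leq2$ contribute $O(1)$, since then $\|\d w\|_{L^\infty}\la\|w\|_{H^3}\la1$. By density we may thus assume that $\hat w_0,\hat w_1\in C_c^\infty(\{|\xi|>1\})$, where $w_j=\int\e^{ix\cdot\xi}\hat w_j\,\d\xi$.

For $\omega\in\mathbb S^2$ let $\varphi^\pm_\omega$ solve the eikonal equation
\[ \dot\varphi^\pm_\omega=\pm|\d\varphi^\pm_\omega|_h,\qquad\varphi^\pm_\omega(t_1,x)=x\cdot\omega . \]
By \eqref{flat} and the method of characteristics, the solution exists on $I\times\R^3$. The difference $\varphi^\pm_\omega-x\cdot\omega\mp(t-t_1)$ vanishes for $|x|\geq4$, and is $O(\epsilon_0)$ together with as many derivatives in $(t,x,\omega)$ as we need. Put
\[ \Psi^\pm=|\xi|\,\varphi^\pm_{\xi/|\xi|},\qquad f^\pm=\frac12\Big(\hat w_0\pm\frac{\hat w_1}{i|\xi|}\Big),\qquad w^\sharp=\sum_\pm\int\e^{i\Psi^\pm}f^\pm(\xi)\,\d\xi . \]
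Then $w^\sharp(t_1)=w_0$, and
\[ \dot w^\sharp(t_1)-w_1=\int\e^{ix\cdot\xi}\Big(\frac{|\xi|_h}{|\xi|}-1\Big)\hat w_1\,\d\xi,\qquad\Box w^\sharp=\sum_\pm\int\e^{i\Psi^\pm}\,i(\Box\Psi^\pm)f^\pm\,\d\xi . \]
On $|\xi|\geq1$ the amplitudes are symbols of orders $0$ and $1$, of size $O(\epsilon_0)$, with compact support in $x$. Also $\partial_x\partial_\xi\Psi^\pm$ is close to the identity. A Fourier integral operator with a homogeneous phase satisfying $\det\partial_x\partial_\xi\Psi\neq0$, and an amplitude of order zero compactly supported in $x$, is bounded on $L^2$ \cite[Chapter IX, \S3.1]{Stein}. Applying this to the two expressions and their first derivatives, we see that they are $O(\epsilon_0)$ in $H^1$ and $L^\infty H^1$ respectively. By \eqref{duhamel},
\begin{equation}\label{error}
\|\d(w-w^\sharp)\wedge\d v\|_{L^2L^2}\la\epsilon_0C_* .
\end{equation}

In polar coordinates,
\[ \d w^\sharp\wedge\d v=\sum_\pm\int_{\mathbb S^2}H^\pm_\omega(\varphi^\pm_\omega)\,(\d\varphi^\pm_\omega\wedge\d v)\,\d\omega,\qquad H^\pm_\omega(\sigma)=i\int_0^\infty\e^{ir\sigma}f^\pm(r\omega)\,r^3\,\d r . \]
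By Plancherel's theorem, $\int_{\mathbb S^2}\|H^\pm_\omega\|_{L^2(\R)}^2\,\d\omega\la\||\xi|^2f^\pm\|_{L^2}^2\la1$. We claim that for $\varphi=\varphi^\pm_\omega$ and any Schwartz function $H$,
\begin{equation}\label{flux}
\|H(\varphi)\,\d\varphi\wedge\d v\|_{L^2L^2}\la\|H\|_{L^2(\R)}.
\end{equation}
To see this, multiply $\Box v$ by $\dot v\int_{-\infty}^\varphi|H|^2$ and integrate by parts over $I\times\R^3$. The terms in which no derivative falls on the weight are $O(\|H\|_{L^2}^2)$. Hence so is the integral of the remaining terms, which up to sign are
\[ |H(\varphi)|^2\Big(\frac{\dot\varphi}2\big(\dot v^2+|\d v|_h^2\big)-\dot v\,h^{ij}\partial_i\varphi\,\partial_jv\Big)=\frac{\dot\varphi}2\,|H(\varphi)|^2\,\Big|\d v-\frac{\dot v}{\dot\varphi}\,\d\varphi\Big|_h^2 . \]
Here $\dot\varphi$ has a fixed sign and modulus close to one. Since $\d\varphi\wedge\d v=\d\varphi\wedge(\d v-\dot v\,\d\varphi/\dot\varphi)$, this proves \eqref{flux}.

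Integrating \eqref{flux} over $\omega$ gives $\|\d w^\sharp\wedge\d v\|_{L^2L^2}\la1$. With \eqref{error} we obtain $C_*\la1+\epsilon_0C_*$, and so $C_*\la1$ when $\epsilon_0$ is small. \qed

\end{document}
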